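\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hth}{\hat\theta_n}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\dist}{dist}

\title{Posterior isoperimetry and the scaling of random-walk Metropolis algorithms in regular models of nearly linear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Large-sample analyses of Metropolis algorithms rest either on a Gaussian approximation of the posterior, which in general needs the dimension $d$ to be small compared with the square root of the sample size $n$, or on bounds for the Hessian of the log-likelihood. We show that neither is necessary. We consider models that satisfy a quantitative form of Le Cam's differentiability in quadratic mean and are identified by smooth moments. The log-likelihood need not be concave or differentiable, and has no prescribed structure. As soon as $n$ exceeds $d$ by a power of $\log n$, we prove that the posterior satisfies, with high prior predictive probability, the Poincar\'e inequality of the Gaussian distribution whose covariance is the inverse Fisher information. The constant is asymptotically sharp, and there is a polynomially small additive remainder. Consequently, the random-walk Metropolis algorithm scaled by the inverse Fisher information mixes in $d^{1+o(1)}$ iterations from a warm start, and the $0.234$ rule maximizes its limiting expected squared jumping distance throughout this range.
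\end{abstract}

\section{Introduction}

\subsection{Random-walk Metropolis algorithms}

Let $\pi_n$ be the posterior density of a parameter $\theta\in\R^d$ given $n$ observations. From a state $\theta$, the random-walk Metropolis (RWM) algorithm proposes
\begin{equation}\label{eq:proposal}
\theta'=\theta+\frac{\ell}{\sqrt{nd}}\,M\epsilon,
\end{equation}
where $\epsilon$ is a standard Gaussian vector, and moves to $\theta'$ with probability $\min\{1,\pi_n(\theta')/\pi_n(\theta)\}$. The user chooses the scale $\ell$ and the matrix $M$. Since no derivatives are evaluated, the algorithm is a natural choice when the log-likelihood is neither smooth nor concave.

\subsection{Optimal-scaling problems in large samples}

For product targets, Roberts, Gelman and Gilks (1997) showed that RWM explores on a time scale of order $d$ and is fastest when it accepts $23.4\%$ of its proposals. Yang, Roberts and Rosenthal (2020) extended this to certain dependent targets. Schmon and Gagnon (2022) proposed to replace assumptions on the dependence between parameters by regularity of the statistical model. Using the Bernstein--von Mises theorem, they let $n\to\infty$ with $d$ fixed, and then let $d\to\infty$. They arrived at the guideline $MM^T=\I(\hth)^{-1}$ and $\ell\approx2.38$, where $\I$ is the Fisher information and $\hth$ is an estimator. This leaves open whether regularity makes RWM efficient when $d$ is not very small compared with $n$. The main issue is whether the posterior has bottlenecks, which acceptance rates cannot reveal.

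Two methods have been used to exclude bottlenecks. The first treats the posterior as a perturbed Gaussian. Belloni and Chernozhukov (2009) obtained a mixing time of order $d^2$ for RWM when the log-posterior is uniformly close to a quadratic on the bulk of the distribution. Tang and Yang (2022) obtained the order $d^{1/3}$ for the Metropolis-adjusted Langevin algorithm when $d$ is below a fractional power of $n$ that depends on the smoothness of the model. These are the results closest to ours. They allow rough likelihoods, but inherit the restrictions of Gaussian approximation. Even for smooth models, the general Bernstein--von Mises theorem of Katsevich (2023) requires $d^2\ll n$.

The second method shows that the observed information is uniformly positive near the true parameter, so that the posterior is locally log-concave (Nickl and Wang, 2020; Bohr and Nickl, 2021; Altmeyer, 2022; see also Wang, Chen and Chewi, 2026). It reaches larger dimensions, but needs two derivatives of the log-likelihood and concentration of its Hessian. Classical large-sample theory needs neither: its local hypothesis is one derivative of the root density in quadratic mean (van der Vaart, 1998, Theorem 10.1).

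\subsection{Contributions}

We show that a hypothesis of this classical kind excludes bottlenecks for $d$ up to $n/(\log n)^{O(1)}$. Our contributions are:
\begin{itemize}
\item[(i)] a weak Poincar\'e inequality for the posterior, with the inverse Fisher information as its matrix and with constant $1+o(1)$ (Section~\ref{sec:large});
\item[(ii)] a mixing time of $d^{1+o(1)}$ from warm starts for RWM tuned as recommended by Schmon and Gagnon, and of order $d\log^2d$ with slightly smaller steps (Section~\ref{sec:mixing});
\item[(iii)] the limiting acceptance rate and expected squared jumping distance (ESJD) when $n$ and $d$ grow together (Section~\ref{sec:scaling}).
\end{itemize}
The first is the main result. Its range of dimensions is the natural one up to logarithms. Already in Gaussian linear regression with Gaussian covariates and a flat prior, its conclusion requires $d/n\to0$.

The proof borrows several tools. These are the Laplacian on vector fields of Helffer and Sj\"ostrand (1994), the exponential weights of Davies (1987), and stochastic localization (Eldan, 2013; Chen and Eldan, 2022). Weak Poincar\'e inequalities were derived from covariance bounds along localization by El Alaoui et al.\ (2023) and Huang et al.\ (2024). One step is inspired by the area theorem of coding theory (M\'easson, Montanari and Urbanke, 2008). The new ingredients are Lemmas~\ref{lem:local} and~\ref{lem:area}, which together bound the posterior covariance in operator norm without a Hessian.

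\subsection{Notation and framework}

The parameter space $\Theta\subset\R^d$ is open, bounded and convex, with smooth boundary. Under $\Prob$, the parameter $\theta$ is drawn from the prior and, given $\theta$, the observations $X_1,\dots,X_n$ are independent with density $p_\theta$. By Markov's inequality, a statement that fails with $\Prob$-probability $\varepsilon^2$ fails with frequentist probability at most $\varepsilon$, for all true values outside a set of prior mass $\varepsilon$.

We write $|\cdot|$ for the Euclidean or Frobenius norm, $|v|_A^2=v^TAv$, and $\osc f=\sup f-\inf f$. In matrix inequalities, a scalar stands for that multiple of the identity. The letters $c$ and $C$ denote positive universal constants, except in Section~\ref{sec:example}. A single number $b\ge\log n$ bounds all the constants of the model, and $\Theta\subset B(0,b)$. We assume throughout that $b$ exceeds a sufficiently large universal constant. One should think of $b$ as a multiple or a power of $\log n$.

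\section{Large-sample isoperimetry of the posterior}\label{sec:large}

We state four assumptions and then the result. The first says that the derivative of $\theta\mapsto\sqrt{p_\theta}$ in quadratic mean is non-degenerate, and varies by at most a small amount $\eta$ over distances $\rho\in(0,1]$.

\begin{assumption}[Regularity]\label{a:reg}
The densities $p_\theta$ are positive and are defined on the $\rho$-neighbourhood of $\Theta$. For every $x$, the function $\theta\mapsto\log p_\theta(x)$ is $b\sqrt d$-Lipschitz there, with oscillation at most $b$. It has a jointly measurable version $s_\theta(x)$ of its almost-everywhere gradient such that $|s_\theta|\le b\sqrt d$ and $b^{-1}\preceq\I(\theta):=\E_\theta[s_\theta s_\theta^T]\preceq b$, and
\begin{equation}\label{eq:dqm}
\int\big(v\cdot s_\theta\sqrt{p_\theta}-v\cdot s_{\theta'}\sqrt{p_{\theta'}}\big)^2\le\eta^2|v|^2\qquad\text{for all }v\in\R^d\text{ and }|\theta-\theta'|\le\rho .
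\end{equation}
\end{assumption}

A score with covariance of order one has length of order $\sqrt d$, so the Lipschitz bound is on the natural scale. Condition \eqref{eq:dqm} involves one direction at a time and allows the score to jump.

Local conditions cannot exclude distant modes, so identifiability is also needed. We ask that some method of moments be available. Only the population moments have to be smooth.

\begin{assumption}[Identification]\label{a:id}
There is a statistic $\psi$ with values in $\R^m$, $m\le bd$, such that $g(\theta):=\E_\theta\psi$ belongs to $C^2(\overline\Theta)$ and, for all $\theta,\theta'\in\overline\Theta$ and unit vectors $v$,
\[
\E_\theta(v\cdot\psi)^2\le b^2,\qquad b^{-1}|\theta-\theta'|\le|g(\theta)-g(\theta')|\le b|\theta-\theta'|,\qquad\|\nabla^2(v\cdot g)\|_\op\le b .
\]
\end{assumption}

The prior need not be log-concave. The usual Gaussian prior with variance $1/d$ per coordinate qualifies once it is truncated far in its tails.

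\begin{assumption}[Prior]\label{a:prior}
The prior density on $\Theta$ is proportional to $e^{-V}$, where $V\in C^2(\overline\Theta)$, $|\nabla V|\le bd$ and $\|\nabla^2V\|_\op\le bd$. Moreover, $\Prob\{\dist(\theta,\partial\Theta)\le1\}\le e^{-10b}$.
\end{assumption}

The last assumption relates $n$ to $d$. We have not tried to optimize the exponents.

\begin{assumption}[Sample size and estimator]\label{a:n}
We have $\eta\le b^{-31}$ and $n\ge b^{121}d/\rho^2$. The estimator $\hth\in\overline\Theta$ satisfies $\Prob\{|\hth-\theta|>\rho/2\}\le e^{-10b}$.
\end{assumption}

If \eqref{eq:dqm} holds with a H\"older modulus $\eta=b\rho^\beta$, for any fixed $\beta>0$, the requirement is just $n\ge d\,b^{O(1)}$. A suitable estimator always exists. Split the sample into $\lceil40b\rceil$ blocks of nearly equal size, and choose $\hth$, when possible, so that $g(\hth)$ is within $\rho/(4b)$ of more than half of the block means of $\psi$. The inequalities of Chebyshev and Hoeffding give the required bound.

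\begin{theorem}\label{thm:main}
Under Assumptions~\ref{a:reg}--\ref{a:n}, there is a function $\mathcal R\ge0$ of the data, with $\E\mathcal R\le e^{-9b}\le n^{-9}$, such that, simultaneously for all bounded $f\in H^1(\Theta)$,
\begin{equation}\label{eq:main}
\Var_{\pi_n}(f)\le\frac{1+b^{-1}}{n}\int|\nabla f|^2_{\I(\hth)^{-1}}\,\dd\pi_n+\mathcal R\,(\osc f)^2 .
\end{equation}
In particular, with probability at least $1-e^{-b}$, we have $\mathcal R\le e^{-8b}$ and
\[
\Cov(\pi_n)\preceq(1+2b^{-1})\,\I(\hth)^{-1}/n .
\]
\end{theorem}

Without the terms $b^{-1}$ and $\mathcal R$, \eqref{eq:main} is the sharp Poincar\'e inequality of the Gaussian distribution in the Bernstein--von Mises theorem. The function $f$ may depend on the data, as a function describing a bottleneck would.

All proofs are in Appendix~\ref{sec:proofs}. That of Theorem~\ref{thm:main} has three stages.

First, we grade functions of $(\theta,X_1,\dots,X_n)$ by their Hoeffding degree in the observations. On vector fields of low degree, the Hessian of the log-likelihood, which exists only as a distribution, acts like its expectation. The Langevin heat flow raises the degree slowly. Hence the low-frequency part of any fixed function has almost no gradient.

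Second, we must exclude the possibility that this part takes different values on well-separated components of the posterior. To do so we add artificial observations that make the posterior essentially log-concave, and exchange them for real observations by an information identity.

Third, these two stages bound the covariance of the posterior and of its Gaussian tilts. Stochastic localization turns these bounds into \eqref{eq:main}.

\section{Tuning guidelines and analysis of RWM}

\subsection{Mixing time}\label{sec:mixing}

For smooth strongly log-concave targets, Andrieu et al.\ (2024) give sharp orders for the spectral gap of RWM. Andrieu and Power (2026) give a general method for transferring Poincar\'e inequalities from diffusions to Markov chains. In our setting the gradient of $\log\pi_n$ has its natural size only on most of the space, and we use a direct comparison of path measures. An initial distribution is called \emph{$W$-warm} if it is bounded by $W\pi_n$.

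\begin{theorem}\label{thm:mix}
Suppose that Assumptions~\ref{a:reg}--\ref{a:n} hold and that $d\ge b$. With probability at least $1-2e^{-b}$, the data have the following property. Let $\ell\in(0,10]$, $\varepsilon\in(0,1)$, $W\ge1$, $\kappa\ge1$ and $M$ satisfy
\[
\kappa^{-1}\I(\hth)^{-1}\preceq MM^T\preceq\I(\hth)^{-1},\qquad A:=\frac{10\kappa dW}{\ell\varepsilon}\le e^b .
\]
Then, from any $W$-warm start, RWM with proposal \eqref{eq:proposal} is within $\varepsilon$ of $\pi_n$ in total variation once the number of iterations exceeds
\[
C\,\frac{\kappa d}{\ell^2}\,\exp\!\big(C\ell\sqrt{\log A}\big)\log A .
\]
\end{theorem}

Take $MM^T=\I(\hth)^{-1}$, and let $W$ and $1/\varepsilon$ be polynomial in $d$. The bound is then $d^{1+o(1)}$ for $\ell=2.38$, and $O(d\log^2d)$ for $\ell=(\log A)^{-1/2}$. It depends neither on $n$ nor on the correlations between parameters. With an isotropic proposal, $\kappa$ is the condition number of $\I(\hth)$.

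\subsection{Connection to scaling limits}\label{sec:scaling}

Theorem~\ref{thm:mix} does not single out a value of $\ell$. The next result does, by replacing the iterated limit of Schmon and Gagnon with a joint one.

\begin{proposition}\label{prop:esjd}
Consider a sequence of models satisfying Assumptions~\ref{a:reg}--\ref{a:n}, with $d\to\infty$. Fix $\ell>0$, let $MM^T=\I(\hth)^{-1}$, and let $\theta^{(0)},\theta^{(1)}$ be consecutive states of the stationary chain. Then, averaging also over the data,
\[
\Prob\{\theta^{(1)}\ne\theta^{(0)}\}\to2\Phi(-\ell/2),\qquad n\,\E\big|\theta^{(1)}-\theta^{(0)}\big|^2_{\I(\hth)}\to2\ell^2\Phi(-\ell/2),
\]
where $\Phi$ is the standard normal distribution function. The second limit is largest at $\ell\approx2.38$, where the first is approximately $0.234$.
\end{proposition}

\section{Hinge regression with heavy-tailed errors}\label{sec:example}

The results need no regression structure, but a regression model gives a short illustration. Let an observation be $(U,O,R)$, where
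\[
R=\max\{0,\,U\cdot\theta+O\}+\xi .
\]
Here $U$, $O$ and $\xi$ are independent, the offset $O$ is standard normal, and $\xi$ has the Student density $f_3$ with three degrees of freedom. The covariate $U$ is symmetric with identity covariance. We assume $|U|\le C\sqrt d$ and $\E(v\cdot U)^4\le C$ for unit $v$, and let later constants depend on these bounds. The prior is Gaussian with variance $1/d$ per coordinate, restricted to $\Theta=B(0,\log n)$. The log-likelihood has kinks of both signs.

The score is a bounded function of the residual multiplied by $U\,1\{U\cdot\theta+O>0\}$. Its length is therefore at most $C\sqrt d$, and by symmetry $\I(\theta)$ is a fixed positive multiple of the identity. Since $f_3$ has polynomial tails, the oscillation of $\log p_\theta$ is at most $C\log n$. Put $\Delta=\theta-\theta'$. As $f_3'/\sqrt{f_3}\in H^1(\R)$ and $O$ has a bounded density, the left-hand side of \eqref{eq:dqm} is at most
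\[
C\,\E\big[(v\cdot U)^2\{(U\cdot\Delta)^2+|U\cdot\Delta|\}\big]\le C\rho|v|^2 .
\]
For $\psi=2RU$, symmetry gives $g(\theta)=\theta$, and $\E_\theta(v\cdot\psi)^2\le C\log^2n$. The prior mass within distance $1$ of the boundary is at most $e^{-c\log^2n}$.

All four assumptions thus hold for large $n$, with $b=C\log n$ and $\rho=cb^{-62}$, whenever $d\le n/(\log n)^C$.

\section{Discussion}

The property of the Gaussian limit that matters for RWM, its isoperimetry, persists almost up to $d=n$. It is governed by the expected information, even when the observed information does not exist.

The results have limitations. They concern well-specified models and most true values under the prior, whereas the earlier results cited above hold at a fixed true value. Assumption~\ref{a:reg} excludes discontinuous likelihoods and imposes boundedness conditions, and Assumption~\ref{a:id} is stronger than the existence of consistent tests. The remainder in \eqref{eq:main} allows traps of very small mass, so we do not obtain a spectral gap. We also do not construct a warm start, and doing so in polynomial time throughout this range of dimensions remains open. Finally, the powers of $b$ are far too large to give useful numerical sample sizes.

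\appendix
\section{Proofs}\label{sec:proofs}

Sections~\ref{sec:A1}--\ref{sec:A3} use only the following \emph{basic conditions}: Assumptions~\ref{a:reg} and~\ref{a:id}, a prior potential $V\in C^2(\overline\Theta)$ with $\nabla^2V\succeq-bd$, and
\[
\eta\le b^{-15},\qquad b^{60}d/\rho^2\le n\le e^b .
\]
No upper bound on the derivatives of $V$ enters the estimates. Put
\[
\delta=b^{-3},\qquad\lambda_*=b^{50}d/\rho^2,\qquad T=2b^2/\lambda_*,\qquad\iota=\inf_{\theta\in\Theta}\lambda_{\min}(\I(\theta))\in[b^{-1},b].
\]
We take one member of the model as the dominating measure, so that $e^{-b}\le p_\theta\le e^b$. A quantity is \emph{negligible} if its absolute value is at most $e^{-cb^2}$. In the proofs, $\approx$ denotes equality up to a negligible term. Negligibility is preserved by square roots and by multiplication by $e^{Cb}$.

Let $\mu$ be a distribution on $\Theta$ with Lipschitz log-density. We write $L_\mu\ge0$ for the self-adjoint operator with form $\int|\nabla f|^2\dd\mu$ on $H^1(\Theta)$. The semigroup $e^{-\tau L_\mu}$ is that of the reversible diffusion $\dd\theta_\tau=\nabla\log\mu\,\dd\tau+\sqrt2\,\dd B_\tau$, reflected at $\partial\Theta$.

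We use two consequences of Girsanov's theorem. Suppose that two such diffusions have the same starting point and that their drifts differ by a field $u$. The relative entropy between their laws on $[0,T]$ is $\frac14\E\int_0^T|u(\theta_\tau)|^2\dd\tau$. If $|u|\le b\sqrt d$, the density of either law with respect to the other has second moment at most $\exp(Tb^2d/2)\le2$.

\subsection{Fisher information as curvature}\label{sec:A1}

\begin{lemma}\label{lem:local}
Consider any prior with potential $V\in C^2(\overline\Theta)$ such that $\nabla^2V\succeq a$, where $a\in\R$. Let $\mu$ be the posterior given $k\ge0$ observations, and suppose that $\lambda:=a+k\iota\ge\max\{\lambda_*,k/(2b)\}$. Then, for every Lipschitz $f$ that does not depend on the observations,
\[
\E\big|\nabla\,1_{[0,(1-\delta)\lambda]}(L_\mu)f(\theta)\big|^2\le e^{-2b^2}\,\E|\nabla f(\theta)|^2 .
\]
\end{lemma}

\begin{proof}
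Norms $\|\cdot\|$ and inner products are those of $L^2$ of the joint law of $(\theta,X_1,\dots,X_k)$. Derivatives are taken in $\theta$, and $s_i=s_\theta(X_i)$.

\emph{Step 1: vector fields.} Let $\mathcal V$ be the space of vector fields $u(\theta,x)$ with $\|u\|+\|\nabla u\|<\infty$ that are tangent to $\partial\Theta$. On $\mathcal V$, the adjoint of $\nabla$ is $\nabla^*u=-\operatorname{div}u-u\cdot\nabla\log\mu$. Set
\[
\D u=\big(\nabla^*u,\ (\partial_ju_l-\partial_lu_j)_{j<l}\big),\qquad Q(u)=\|\D u\|^2 .
\]
For a bounded vector field $\zeta$ and $u,v\in\mathcal V$, define
\[
B_\zeta(v,u)=\E\big[(\zeta\cdot u)\nabla^*v-\zeta\cdot(v\cdot\nabla)u\big].
\]
If $\zeta$ is Lipschitz in $\theta$, this equals $\E\sum_{j,l}v_j(\partial_j\zeta_l)u_l$.

For a density $e^{-U}$ with $U\in C^2$ and a tangent field $u$, two integrations by parts give the Bochner--Reilly identity
\[
\int_\Theta|\D u|^2e^{-U}=\int_\Theta\big(|\nabla u|^2+u^T\nabla^2U\,u\big)e^{-U}+\int_{\partial\Theta}\mathrm{II}(u,u)\,e^{-U}.
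\]
The second fundamental form $\mathrm{II}$ is nonnegative by convexity. Apply the identity, for fixed data, with mollified log-likelihoods, and write their Hessian terms in the form $B$. The mollified scores converge boundedly almost everywhere. In the limit we find that each $B_{s_i}$ is symmetric and that
\begin{equation}\label{eq:bochner}
Q(u)\ge\|\nabla u\|^2+a\|u\|^2-\sum_{i=1}^kB_{s_i}(u,u).
\end{equation}

As the scores are bounded, \eqref{eq:bochner} shows that $Q$ is a closed form on $\mathcal V$. Let $\mathsf A\ge0$ be its operator, which acts separately for each value of the data. For fixed data, $L_\mu$ has discrete spectrum, and its eigenfunctions $\phi$ lie in $H^2(\Theta)$ and satisfy the Neumann condition. Since $\D\nabla\phi=(L_\mu\phi,0)$, we have $\mathsf A\nabla\phi=\nabla L_\mu\phi$. Expanding $f$ in eigenfunctions gives
\begin{equation}\label{eq:inter}
\nabla\,1_{[0,(1-\delta)\lambda]}(L_\mu)f=1_{[0,(1-\delta)\lambda]}(\mathsf A)\nabla f .
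\end{equation}

\emph{Step 2: the degree.} Let $E_i$ denote integration of $X_i$ against $p_\theta$, and let $\Delta_i=1-E_i$. These are commuting orthogonal projections that preserve $\mathcal V$. The eigenvalues of $N=\sum_i\Delta_i$ are called \emph{degrees}. Note that $\sum_i\|\Delta_iw\|^2=\langle w,Nw\rangle$.

Put $G_iw=E_i[s_i\otimes w]$. Because $E_is_i=0$ and $\I\preceq b$, we have $G_i=E_iG_i\Delta_i$ and $\|G_iw\|\le\sqrt b\,\|\Delta_iw\|$. Differentiation under the integral, followed by duality, gives
\begin{equation}\label{eq:comm}
\nabla E_iw=E_i\nabla w+G_iw,\qquad\nabla^*E_iu=E_i\nabla^*u-s_i\cdot E_iu .
\end{equation}

The operator $G=\sum_iG_i$ lowers the degree by one. Let $w=\sum_{|J|=r}w_J$ be the Hoeffding decomposition of a function of degree $r$. The component of $Gw$ indexed by $J'$ is $\sum_{i\notin J'}G_iw_{J'\cup\{i\}}$, so the Cauchy--Schwarz inequality gives $\|Gw\|^2\le kbr\|w\|^2$. By \eqref{eq:comm}, $[\nabla,N]=-G=-[G,N]$. Hence $\nabla+G$ and $\nabla^*+G^*$ commute with $N$, and
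\begin{equation}\label{eq:split}
\D=\D_0+\D_++\D_- ,
\end{equation}
where $\D_0$ preserves the degree and $\D_\pm$ changes it by $\pm1$. Between degrees $r-1$ and $r$, the norm of $\D_\pm$ is at most $\sqrt{2kbr}$.

\emph{Step 3: fields of low degree.} Let $q=\lceil b^{17}\rceil$ and $\lambda_1=(1-\delta/2)\lambda$. We claim that
\begin{equation}\label{eq:coercive}
Q(u)\ge\lambda_1\|u\|^2\qquad\text{for all }u\in\mathcal V\text{ of degree at most }q .
\end{equation}
For $k=0$ this follows from \eqref{eq:bochner}. Let $k\ge1$ and $\|u\|=1$, and write
\[
u^i=E_iu,\qquad v^i=\Delta_iu,\qquad\Xi=\sqrt{Q(u)}+\|\nabla u\|+\sqrt{kb}.
\]
The degrees of $\nabla u$ and $\nabla^*u$ are at most $q$ and $q+1$. Therefore \eqref{eq:comm} gives
\begin{equation}\label{eq:es}
\sum_i\|v^i\|^2\le q,\qquad\sum_i\|\nabla v^i\|^2\le4q\,\Xi^2,\qquad\sum_i\|\nabla^*v^i\|^2\le4q\,\Xi^2,\qquad\|\nabla u^i\|\le\Xi .
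\end{equation}
By symmetry, $B_{s_i}(u,u)=B_{s_i}(u^i,u^i)+2B_{s_i}(v^i,u^i)+B_{s_i}(v^i,v^i)$.

For the first term, note that $u^i$, $\nabla u^i$ and $E_i\nabla^*u$ do not depend on $X_i$. Thus \eqref{eq:comm} yields
\[
-\sum_iB_{s_i}(u^i,u^i)=\sum_i\E(s_i\cdot u^i)^2\ge\iota\sum_i\big(1-\|v^i\|^2\big)\ge k\iota-bq .
\]
For the last term, the bound $|s_i|\le b\sqrt d$ and \eqref{eq:es} give $\sum_i|B_{s_i}(v^i,v^i)|\le4bq\sqrt d\,\Xi$.

For the cross term we smooth the score. Let $Z$ have independent coordinates with density $r^{-1}\cos^2(\pi z/2r)$ on $[-r,r]$, where $r=\rho/\sqrt d$, and let $\omega$ be its joint density. Then $|Z|\le\rho$, and $\nabla\log\omega(Z)$ is centred with covariance $\pi^2d/\rho^2$ times the identity. Put
\[
e_\theta=s_\theta\sqrt{p_\theta},\qquad\bar s_\theta=\E_Z[e_{\theta+Z}]/\sqrt{p_\theta}.
\]
The field $\bar s_\theta$ is Lipschitz in $\theta$. For a fixed unit vector $w$, \eqref{eq:dqm} gives $\E_\theta(w\cdot(s_\theta-\bar s_\theta))^2\le\eta^2$. Moreover,
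\[
\nabla(w\cdot\bar s_\theta)=-\frac{\E_Z\big[\{w\cdot(e_{\theta+Z}-e_\theta)\}\nabla\log\omega(Z)\big]}{\sqrt{p_\theta}}-\frac12(w\cdot\bar s_\theta)s_\theta .
\]
By Bessel's inequality in $Z$ and \eqref{eq:dqm}, the $L^2(p_\theta)$ norm of this vector is at most
\[
\pi\eta\sqrt d/\rho+\tfrac12b\sqrt d(\sqrt b+\eta)\le b^2\sqrt d/\rho .
\]
Since $u^i$ and $\partial_ju^i$ do not depend on $X_i$, these bounds apply with them in place of $w$. Writing $\bar s_i=\bar s_\theta(X_i)$, we obtain
\begin{align*}
\sum_i|B_{s_i-\bar s_i}(v^i,u^i)|&\le\eta\sum_i\big(\|\nabla^*v^i\|+\|v^i\|\|\nabla u^i\|\big)\le3\eta\sqrt{kq}\,\Xi,\\
\sum_i|B_{\bar s_i}(v^i,u^i)|&\le\frac{b^2\sqrt d}{\rho}\sum_i\|v^i\|\le\frac{b^2\sqrt{dq}}{\rho}\,\Xi .
\end{align*}

Insert these estimates into \eqref{eq:bochner}, and use $k\le2b\lambda$, $\eta\le b^{-15}$ and $\lambda\ge\lambda_*$. This gives
\[
Q(u)\ge\|\nabla u\|^2+\lambda-bq-Cb^{-6}\sqrt\lambda\,\Xi .
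\]
We may assume that $Q(u)\le\lambda$, in which case $\Xi\le\|\nabla u\|+2b\sqrt\lambda$. Completing the square in $\|\nabla u\|$ gives $Q(u)\ge(1-Cb^{-5})\lambda$. This proves \eqref{eq:coercive}.

\emph{Step 4: the heat flow.} Normalize $\|\nabla f\|=1$, and let $u_\tau=e^{-\tau\mathsf A}\nabla f$ for $\tau\le\tau_1:=b^6/\lambda$. The initial field has degree zero. Put $\gamma=b^{-9}$, $\mathsf W=\exp(\gamma\min\{N,q\})$ and $v=\mathsf Wu_\tau$. Using $\langle y,y'\rangle\ge-\|y-y'\|^2/4$, we get
\[
\frac{\dd}{\dd\tau}\|v\|^2=-2\langle\mathsf W\D\mathsf W^{-1}v,\mathsf W^{-1}\D\mathsf Wv\rangle\le\tfrac12\big\|(\mathsf W\D\mathsf W^{-1}-\mathsf W^{-1}\D\mathsf W)v\big\|^2\le C\gamma^2kbq\,\|v\|^2 .
\]
For the last inequality, \eqref{eq:split} shows that the operator in parentheses is $2\sinh(\gamma)(\D_+-\D_-)$, restricted to transitions between degrees at most $q$. As $\gamma kb\tau_1\le2/b$, it follows that
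\[
\|1_{\{N\ge q\}}u_\tau\|\le e^{-\gamma q}\|v\|\le e^{-b^8/2}.
\]

Let $P=1_{\{N\le q\}}$. The commutator $[\D,P]$ acts only on degrees $q$ and $q+1$, and has norm at most $Cb\sqrt{\lambda q}$. Applying \eqref{eq:coercive} to $Pu_\tau$ therefore gives
\[
\|\D u_\tau\|\ge\|P\D u_\tau\|\ge\sqrt{\lambda_1}\,\|u_\tau\|-Cb\sqrt{\lambda q}\,e^{-b^8/2}.
\]
Since $\|u_\tau\|\le1$, this implies $Q(u_\tau)\ge\lambda_1\|u_\tau\|^2-\lambda e^{-b^7}$. Integrating $\frac{\dd}{\dd\tau}\|u_\tau\|^2=-2Q(u_\tau)$ yields $\|u_{\tau_1}\|^2\le e^{-2\lambda_1\tau_1}+2b^6e^{-b^7}$. By the spectral theorem,
\[
\|1_{[0,(1-\delta)\lambda]}(\mathsf A)\nabla f\|^2\le e^{2(1-\delta)b^6}\|u_{\tau_1}\|^2\le e^{-b^3}+2b^6e^{2b^6-b^7}\le e^{-2b^2}.
\]
Together with \eqref{eq:inter}, this proves the lemma.
\end{proof}

\subsection{Excluding separated components}

\begin{lemma}\label{lem:area}
Under the basic conditions, the posterior $\mu$ given $n$ observations satisfies
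\[
\E\sum_{j=1}^d\Var_\mu\big(e^{-TL_\mu}\theta_j\big)\le e^{-30b},
\]
where $\theta_j$ is the $j$th coordinate function.
\end{lemma}

\begin{proof}
We use three types of observation, all conditionally independent given $\theta$.
\begin{itemize}
\item A \emph{datum} is a draw from $p_\theta$.
\item A \emph{bit} is a pair $(j,\sigma)$, where $j$ is uniform on $\{1,\dots,m\}$ and $\sigma\in\{\pm1\}$ has conditional mean $g_j(\theta)/(2b)$.
\item A \emph{probe} is defined in the same way, with $j$ uniform on $\{1,\dots,d\}$ and mean $\theta_j/(2b)$.
\end{itemize}
For each type $o$, the likelihood $p^o(\theta,z)$ with respect to a reference probability measure lies in $[e^{-b},e^b]$, and its logarithm is $b\sqrt d$-Lipschitz. The likelihood of a probe is log-concave.

Let $h_0=\lceil b^6\lambda_*\rceil$, $r_0=mh_0$ and $r_1=m\lceil e^{100b}\rceil$. A \emph{state} $S=(k,r,e)$ prescribes $k\le n$ data, $r\le r_1$ bits and $e\le1$ probes. Write $\mu_S$ for the resulting posterior and $K_S=e^{-TL_{\mu_S}}$. Write $S+o$ for the state with one more observation of type $o$. Call $S$ \emph{admissible} if $r\ge r_0$ or $k\ge n/2$. Adding observations preserves admissibility.

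\emph{Step 1: the likelihood of the bits.} Let $n_{j\sigma}$ count the bits equal to $(j,\sigma)$, and let $n_j=\sum_\sigma n_{j\sigma}$. The negative log-likelihood of the bits is $F\circ g$, where
\[
F(y)=-\sum_{j,\sigma}n_{j\sigma}\log\big(1+\sigma y_j/(2b)\big),\qquad\frac{n_j}{9b^2}\le\partial_j^2F\le\frac{n_j}{b^2}\quad\text{on }[-b,b]^m .
\]
Put $h=\max\{r/m,h_0\}$, so that $m/h\le b^{-54}$. At the true parameter $\theta$, the derivative $\partial_jF(g(\theta))$ is a sum of independent centred terms bounded by $1/b$, with total variance at most $h/b^2$. By Bernstein's inequality, outside an event of negligible probability, every $j$ satisfies
\[
|\partial_jF(g(\theta))|\le\sqrt h,\qquad n_j\le2h,\qquad\text{and}\quad n_j\ge h/2\ \text{ if }r\ge r_0 .
\]
Suppose that these bounds hold. By Assumption~\ref{a:id}, for every $\vartheta\in\Theta$,
\[
\Big\|\sum_j\partial_jF(g(\vartheta))\nabla^2g_j(\vartheta)\Big\|_\op\le b\sqrt{mh}+2h|\vartheta-\theta| .
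\]
Hence $\nabla^2(F\circ g)\succeq-5bh$ on $\Theta$.

If $r\ge r_0$, the other part of the Hessian, $(Dg)^T\nabla^2F\,Dg$, is at least $h/(18b^4)$. So $\nabla^2(F\circ g)\succeq hb^{-5}$ on $\Theta\cap B(\theta,b^{-5})$. Strong convexity of $F$ also shows that a minimizer $\tilde\theta$ of $F\circ g$ over $\overline\Theta$ satisfies
\begin{equation}\label{eq:pilot}
|\tilde\theta-\theta|\le36b^3\sqrt{m/h}\le b^{-7}.
\end{equation}
Choose a convex radial $C^2$ function $\chi$, centred at $\tilde\theta$, that vanishes on $B(\tilde\theta,b^{-6})$, has $\nabla^2\chi\succeq1$ outside $B(\tilde\theta,4b^{-6})$, and has $\nabla^2\chi\preceq2$ everywhere. It depends only on the bits. Thus, for $r\ge r_0$ and outside an event of negligible probability,
\begin{equation}\label{eq:penalty}
\nabla^2(F\circ g+6bh\chi)\succeq hb^{-5}\ \text{ on }\Theta,\qquad\text{and}\qquad\chi=0\ \text{ near }\theta .
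\end{equation}

\emph{Step 2: $K_Sf$ is almost constant along paths.} Let $(\theta_\tau)$ be the diffusion for $\mu_S$, started at the true parameter $\theta$. Given the observations, it is stationary. Let $f$ be deterministic, with supremum and Lipschitz norms at most $e^{Cb}$. We claim that
\begin{align}
\E|K_Sf(\theta_T)-K_Sf(\theta)|&\approx0&&\text{if $S$ is admissible},\label{eq:slow}\\
\E|K_Sf(\theta)-\mu_Sf|&\approx0&&\text{if $k=0$ and $r\ge r_0$}.\label{eq:base}
\end{align}
Condition on the bits and the probe, and regard their likelihood as part of the prior. Whenever Lemma~\ref{lem:local} applies to a prior, the corresponding kernel $K$ satisfies
\[
\E|Kf(\theta_T)-Kf(\theta)|^2\le2T\,\E|\nabla Kf|^2\le2T\big(e^{-2b^2}+e^{-2(1-\delta)\lambda_*T}\big)\E|\nabla f|^2\approx0 .
\]
If $r<r_0$ and $k\ge n/2$, the lemma applies with $a=-bd-5bh_0\ge-k/(2b)$, except on a set of bits of negligible probability. This gives \eqref{eq:slow} in that case.

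If $r\ge r_0$, add $6bh\chi$ to the potential. Except on a set of bits of negligible probability, the modified prior has curvature at least $hb^{-5}-bd\ge\lambda_*$, and the lemma applies for every $k$. When $k=0$, the modified diffusion also has spectral gap at least $\lambda_*$. So \eqref{eq:slow} and \eqref{eq:base} hold for the modified model.

It remains to undo the modification. The expected total variation distance between the two conditional priors is at most $\Prob\{\chi(\theta)>0\}\approx0$. By stationarity, the expected relative entropy of the original path law with respect to the modified one, from the same starting point, is $\frac T4\E|6bh\nabla\chi(\theta)|^2$. This is negligible by \eqref{eq:penalty}. By Pinsker's inequality, the two joint laws of observations and paths differ negligibly in total variation, and the two versions of $K_Sf$ and of $\mu_Sf$ differ negligibly in $L^1$. This proves the claim.

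\emph{Step 3: an information identity.} For admissible $S$, define
\[
\Gamma(S,o)=\E\,\KL\big(K_Sp^o(\theta,\cdot)\,\big\|\,\mu_Sp^o\big)\ge0 .
\]
Both arguments are probability densities in $z$. Let $z$ be a new observation of type $o$. Reversibility gives
\[
\Gamma(S,o)=\E\log\frac{K_Sp^o(\theta_T,z)}{\mu_Sp^o(z)}.
\]
By \eqref{eq:slow} and the bounds on $p^o$, we may replace $\theta_T$ by $\theta$:
\begin{equation}\label{eq:gamma}
\Gamma(S,o)\approx\E\log\frac{K_Sp^o(\theta,z)}{\mu_Sp^o(z)}.
\end{equation}

We claim that the order in which two observations are added does not matter:
\begin{equation}\label{eq:cocycle}
\Gamma(S,o)+\Gamma(S+o,o')\approx\Gamma(S,o')+\Gamma(S+o',o).
\end{equation}
Let $z,z'$ be the two new observations, and $p,p'$ their likelihoods. Put $K=K_S$ and $K^+=K_{S+o}$, and define the function
\[
w=\log\frac{K(pp')}{Kp\;K^+p'}.
\]

Apply \eqref{eq:slow} for fixed values of the new observations, whose densities are at most $e^b$. It shows that $\log K(pp')$ and $\log Kp$ have negligible increments in $L^1$ over time $T$ along the diffusion for $\mu_S$. The same holds for $\log K^+p'$ along the diffusion for $\mu_{S+o}$. The two drifts differ by at most $b\sqrt d$, and all these logarithms are $O(b)$. Girsanov's theorem and the Cauchy--Schwarz inequality therefore give $\E|w(\theta_T)-w(\theta)|\approx0$ along either diffusion.

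Along the diffusion for $\mu_S$, the conditional density of $(z,z')$, given $\theta_T$ and the observations in $S$, is $K(pp')(\theta_T)$. The product $Kp\,K^+p'$ is also a probability density in $(z,z')$. So $\E w(\theta_T)$ is an expected relative entropy, and is nonnegative.

Along the diffusion for $\mu_{S+o}$, the conditional density of $z'$, given $\theta_T$ and the observations in $S+o$, is $K^+p'(\theta_T)$. The ratio $K(pp')/Kp$ is also a probability density in $z'$. So in this case $\E w(\theta_T)\le0$.

It follows that $\E w(\theta)\approx0$. Since $\mu_S(p)\,\mu_{S+o}(p')=\mu_S(pp')$, equation \eqref{eq:gamma} now gives
\[
\Gamma(S,o)+\Gamma(S+o,o')\approx\E\log\frac{K(pp')(\theta)}{\mu_S(pp')}.
\]
The right-hand side is symmetric in $o$ and $o'$, which proves \eqref{eq:cocycle}.

\emph{Step 4: comparing the types.} Let $\mathsf d=|K_Sg(\theta)-\mu_Sg|$. For a bit, bounding relative entropy by the $\chi^2$ divergence gives $\Gamma(S,\text{bit})\le\E\,\mathsf d^2/(2b^2m)$.

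For a datum, the two densities $P_1,P_2$ in the definition of $\Gamma$ are mixtures of the model. Under them, $\psi$ has means $K_Sg(\theta)$ and $\mu_Sg$. The Cauchy--Schwarz inequality gives
\[
\mathsf d^2\le4b^2\int(\sqrt{P_1}-\sqrt{P_2})^2\le4b^2\KL(P_1\|P_2).
\]
Therefore
\begin{equation}\label{eq:exchange}
\Gamma(S,\text{datum})\ge\tfrac m2\,\Gamma(S,\text{bit}).
\end{equation}
For a probe, Pinsker's inequality gives
\begin{equation}\label{eq:probe}
\E\sum_j\Var_{\mu_S}(K_S\theta_j)\le8b^2d\;\Gamma(S,\text{probe}).
\end{equation}
Finally, if $r=r_1$, the Lipschitz bound on $p^o$ and \eqref{eq:pilot} give, for every type,
\begin{equation}\label{eq:top}
\Gamma(S,o)\le e^{2b}\,\E\int|K_Sp^o-\mu_Sp^o|\le2e^{3b}b\sqrt d\;\E|\theta-\tilde\theta|\le e^{-45b}.
\end{equation}

\emph{Step 5: exchanging bits for data.} For admissible $(k,r,e)$, let
\[
H(k,r,e)=\sum_{r\le r'<r_1}\Gamma\big((k,r',e),\text{bit}\big).
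\]
This quantity is nonnegative and nonincreasing in $r$. Put $\varepsilon_1=e^{-44b}$. Take $o'$ to be a bit in \eqref{eq:cocycle}, and sum over the number of bits. The terms of type $o$ telescope, and \eqref{eq:top} gives
\begin{equation}\label{eq:H}
|H(S)-H(S+o)-\Gamma(S,o)|\le\varepsilon_1,\qquad o\in\{\text{datum},\text{probe}\}.
\end{equation}
By \eqref{eq:base}, $H(0,r_0,0)\approx0$. Since $\Gamma\ge0$, \eqref{eq:H} gives $H(k,r_0,0)\le(n+1)\varepsilon_1$ for all $k\le n$.

For $k\ge n/2$, set $\Psi_k=\sum_{r<r_0}H(k,r,0)$. Then $H(k,0,0)\le\Psi_k\le r_0H(k,0,0)\le e^{Cb}$. By \eqref{eq:H} and \eqref{eq:exchange}, for $n/2\le k<n$,
\[
\Psi_k-\Psi_{k+1}\ge\frac m2\big\{H(k,0,0)-H(k,r_0,0)\big\}-r_0\varepsilon_1\ge\frac{\Psi_k}{2h_0}-e^{3b}\varepsilon_1 ,
\]
where we used $m,h_0\le n\le e^b$. As $n/h_0\ge b^4/2$, iterating this inequality gives $H(n,0,0)\le\Psi_n\le e^{5b}\varepsilon_1$.

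Finally, \eqref{eq:H} and $H(n,0,1)\ge0$ give $\Gamma((n,0,0),\text{probe})\le2e^{-39b}$. The lemma follows from \eqref{eq:probe}.
\end{proof}

\subsection{From covariances to all functions}\label{sec:A3}

Let $Y_t=t\theta+B_t$, where $B$ is an independent Brownian motion. Let $\mu_t$ be the posterior given $X=(X_1,\dots,X_n)$ and $Y_t$, so that $\mu_0=\mu$.

\begin{lemma}\label{lem:loc}
Under the basic conditions, there is a function $\mathcal R_0\ge0$ of $X$, with $\E\mathcal R_0\le e^{-18b}$, such that every $f\in H^1(\Theta)$ with $\osc f\le1$ satisfies
\begin{align}
\Var_\mu f&\le(1+2b^{-2})\,\E[\Var_{\mu_{t_0}}f\mid X]+\mathcal R_0,\qquad t_0:=n/b^3,\label{eq:short}\\
\Var_\mu f&\le\frac{1+Cb^{-2}}{n\iota}\int|\nabla f|^2\dd\mu+\mathcal R_0 .\label{eq:long}
\end{align}
\end{lemma}

\begin{proof}
Given $Y_t$, the model is unchanged and the prior has curvature at least $t-bd$. Lemmas~\ref{lem:local} and~\ref{lem:area} therefore apply conditionally on $Y_t$. Let
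\[
\lambda_t=(1-2\delta)(t+n\iota)\le(1-\delta)(t-bd+n\iota),\qquad\Pi=1_{(0,\lambda_t]}(L_{\mu_t}),\qquad K=e^{-TL_{\mu_t}}.
\]
For a unit vector $v$, the function $v\cdot\theta$ has Dirichlet energy one. Splitting its spectrum at $\lambda_t$ and taking the supremum over $v$ gives, with norms in $L^2(\mu_t)$,
\[
\|\Cov\mu_t\|_\op\le\frac1{\lambda_t}+\sum_j\|\Pi\theta_j\|^2 .
\]
Since $(1-e^{-x})^2\le x$ for $x\ge0$,
\[
\|\Pi\theta_j\|\le\|\Pi K\theta_j\|+\|(1-K)\Pi\theta_j\|\le\Var_{\mu_t}(K\theta_j)^{1/2}+\sqrt T\,\|\nabla\Pi\theta_j\| .
\]
By the two lemmas, the excess $D_t=(\|\Cov\mu_t\|_\op-1/\lambda_t)_+$ satisfies $\E D_t\le e^{-29b}$.

Fix $X$ and $f$, and put $v(t)=\E[\Var_{\mu_t}f\mid X]$. By the filtering equation, $\mu_tf$ is a martingale with quadratic variation $|\Cov_{\mu_t}(f,\theta)|^2\dd t$. We also have $|\Cov_{\mu_t}(f,\theta)|^2\le\|\Cov\mu_t\|_\op\Var_{\mu_t}f$. Hence
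\[
v'(t)\ge-v(t)/\lambda_t-\E[D_t\mid X].
\]
Let $t_1=e^{5b}$. For $t\le t_1$, integration gives
\[
v(0)\le\Lambda(t)v(t)+\mathcal R_0,\qquad\Lambda(t)=\Big(1+\frac t{n\iota}\Big)^{1/(1-2\delta)},\qquad\mathcal R_0=\Lambda(t_1)\int_0^{t_1}\E[D_t\mid X]\,\dd t .
\]
We have $\Lambda(t_0)\le1+2b^{-2}$ and $\Lambda(t_1)\le(1+Cb^{-2})t_1/(n\iota)$. This proves \eqref{eq:short} and the bound on $\E\mathcal R_0$.

For \eqref{eq:long} we use a standard perturbation argument. The measure $\mu_{t_1}$ is proportional to $e^{\mathcal L}$ times a $(t_1-bd)$-strongly log-concave measure, where the log-likelihood $\mathcal L$ is $e^{2b}$-Lipschitz. Apply the Poincar\'e inequality of the latter measure to $(f-f_0)e^{\mathcal L/2}$, with the constant $f_0$ chosen to centre this function. The triangle inequality gives
\[
\Var_{\mu_{t_1}}f\le\big(\sqrt{t_1-bd}-e^{2b}/2\big)^{-2}\int|\nabla f|^2\dd\mu_{t_1}\le\frac{1+b^{-2}}{t_1}\int|\nabla f|^2\dd\mu_{t_1}.
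\]
As $\E[\mu_{t_1}\mid X]=\mu$, \eqref{eq:long} follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\osc f\le1$. Let $y=Y_{t_0}/t_0$ and $\Theta_y=B(y,\rho/2)$. Gaussian concentration gives $\Prob\{\theta\notin\Theta_y\}\le e^{-b^2/2}$. By Assumptions~\ref{a:prior} and~\ref{a:n}, the event
\[
\mathcal G=\{\theta\in\Theta_y\subset\Theta,\ |y-\hth|\le\rho\}
\]
satisfies $\Prob(\mathcal G^c)\le3e^{-10b}$. By \eqref{eq:dqm} and the triangle inequality,
\begin{equation}\label{eq:fisher}
\I(\vartheta)\preceq(1+\eta\sqrt b)^2\,\I(\vartheta')\qquad\text{whenever }|\vartheta-\vartheta'|\le\rho .
\end{equation}

Fix $y$ with $\Theta_y\subset\Theta$, condition on $\theta\in\Theta_y$, and use the parameter $\I(y)^{1/2}(\theta-y)$. The new model satisfies the basic conditions with $(b^2,\rho/\sqrt b,\eta\sqrt b)$ in place of $(b,\rho,\eta)$. By \eqref{eq:fisher}, its constant $\iota$ is at least $(1+\eta\sqrt b)^{-2}$. Its posterior is $\mu'=\mu_{t_0}(\cdot\mid\Theta_y)$. Hence \eqref{eq:long} gives
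\[
\Var_{\mu'}f\le\frac{1+b^{-2}}n\int|\nabla f|^2_{\I(y)^{-1}}\dd\mu'+\mathcal R_y(X),
\]
where $\mathcal R_y$ has expectation at most $e^{-18b^2}$ in this conditional model.

When $|y-\hth|\le\rho$, \eqref{eq:fisher} allows us to replace $\I(y)$ by $\I(\hth)$, at the cost of a factor $(1+\eta\sqrt b)^2$. Also,
\[
\Var_{\mu_{t_0}}f\le\mu_{t_0}(\Theta_y)\Var_{\mu'}f+\mu_{t_0}(\Theta_y^c).
\]
For all remaining values of $y$, bound the variance by one. Averaging over $y$ given $X$ and applying \eqref{eq:short} gives \eqref{eq:main}, with
\[
\mathcal R=\mathcal R_0+2\,\E[1_{\mathcal G}\mathcal R_y(X)+1_{\mathcal G^c}\mid X],\qquad\E\mathcal R\le e^{-9b}.
\]
The last assertion follows from Markov's inequality and the choice $f=v\cdot\theta$, for which $\osc f\le2b|v|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
\emph{Step 1: the event for the data.} Given $\theta$, the vectors $\I(\theta)^{-1/2}s_\theta(X_i)$ are independent and centred, with identity covariance and length at most $b^{3/2}\sqrt d$. By Talagrand's inequality (Bousquet, 2002), their sum has length at most
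\[
2\sqrt{nd}+C\sqrt{nu}+Cb^{3/2}\sqrt d\,u
\]
with probability at least $1-e^{-u}$. Take $u=10b\le10d$, and use \eqref{eq:fisher} and Assumptions~\ref{a:prior} and~\ref{a:n}. We find that the set
\[
\mathcal B=\big\{\vartheta:\dist(\vartheta,\partial\Theta)\le1\ \text{ or }\ |\nabla\log\pi_n(\vartheta)|^2_{\I(\hth)^{-1}}>Cnd\big\}
\]
satisfies $\E\pi_n(\mathcal B)\le3e^{-10b}$. So, with probability at least $1-2e^{-b}$, both $\pi_n(\mathcal B)$ and $\mathcal R$ are at most $e^{-8b}$. Fix such data.

Pass to the coordinates $z=\sqrt n\,M^{-1}\theta$, and call the target $\pi$. The proposal variance becomes $\sigma^2=\ell^2/d$. Off $\mathcal B$, we have $|\nabla\log\pi|^2\le Cd$, and the distance to the boundary is at least $\sqrt{n/b}$. Everywhere, $|\nabla\log\pi|^2\le4b^3nd$. For $\osc f\le1$, Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:wpi}
\Var_\pi f\le2\kappa\int|\nabla f|^2\dd\pi+e^{-8b}.
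\end{equation}

\emph{Step 2: the diffusion.} Let $\mathbb Q$ be the stationary law on $[0,\sigma^2]$ of the reflected diffusion $\dd z_\tau=\frac12\nabla\log\pi\,\dd\tau+\dd B_\tau$, and let $P_\tau$ be its semigroup. Apply \eqref{eq:wpi} to $P_\tau f$ and integrate over $\tau\le\sigma^2/2$. For measurable $f$ with $\osc f\le1$, this gives
\begin{equation}\label{eq:diff}
\tfrac12\E_{\mathbb Q}\{f(z_{\sigma^2})-f(z_0)\}^2=\Var_\pi f-\Var_\pi P_{\sigma^2/2}f\ge\gamma_0(\Var_\pi f-e^{-8b}),
\end{equation}
where $\gamma_0=1-e^{-\sigma^2/(4\kappa)}\ge\ell^2/(8\kappa d)$.

\emph{Step 3: comparison with RWM.} Let $\mathbb W$ be Wiener measure with Lebesgue initial distribution. On paths that avoid the boundary, Girsanov's theorem gives
\[
\frac{\dd\mathbb Q}{\dd\mathbb W}=\pi(z_0)\exp\big(\mathsf N+\tfrac12\langle\mathsf N\rangle\big),\qquad\mathsf N=\tfrac12\int_0^{\sigma^2}\nabla\log\pi(z_\tau)\cdot\dd B_\tau .
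\]
The expected time spent in $\mathcal B$ is at most $\sigma^2e^{-8b}$. By Markov's inequality, $\langle\mathsf N\rangle\le C\ell^2$ outside an event of probability $b^3ne^{-8b}$. When this bound holds, the drift moves the path by at most $\sigma\langle\mathsf N\rangle^{1/2}\le C$. The Brownian part moves it by at most $C\sigma(\sqrt d+b)\le C\sqrt b$, outside an event of negligible probability. Under these two bounds, a path started off $\mathcal B$ does not reach the boundary.

Let $\beta=C(1+\ell\sqrt{\log A})$. The exponential martingale inequality now shows that, with $\mathbb Q$-probability at least $1-A^{-3}-e^{-6b}$, the path avoids the boundary and $\dd\mathbb Q/\dd\mathbb W\le e^\beta\pi(z_0)$. Both measures are invariant under time reversal, so the same statement holds with $\pi(z_{\sigma^2})$. Thus, outside an event of probability $3A^{-3}$,
\[
\frac{\dd\mathbb Q}{\dd\mathbb W}\le e^\beta\min\{\pi(z_0),\pi(z_{\sigma^2})\}.
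\]

Let $P$ be the RWM kernel. Its Dirichlet form is
\[
\mathcal E(f)=\tfrac12\int\{f(z_{\sigma^2})-f(z_0)\}^2\min\{\pi(z_0),\pi(z_{\sigma^2})\}\,\dd\mathbb W .
\]
Combining the last two displays with \eqref{eq:diff} gives, for $\osc f\le1$,
\[
\mathcal E(f)\ge e^{-\beta}\gamma_0\big(\Var_\pi f-e^{-8b}-3A^{-3}/\gamma_0\big)\ge e^{-\beta}\gamma_0\big(\Var_\pi f-\varepsilon^2/W^2\big).
\]

\emph{Step 4: iteration.} With Gaussian proposals, $P$ is a positive operator (Baxendale, 2005, Lemma 3.1). Hence $\Var_\pi Pf\le\Var_\pi f-\mathcal E(f)$. Since $P$ does not increase oscillations,
\[
\Var_\pi P^kf\le(1-e^{-\beta}\gamma_0)^k+\varepsilon^2/W^2 .
\]
Take $f$ to be the density of the initial law with respect to $\pi$, divided by $W$. For $k\ge2e^\beta\gamma_0^{-1}\log A$, the $\chi^2$ divergence from $\pi$ after $k$ iterations is at most $2\varepsilon^2$. The total variation distance is therefore at most $\varepsilon$.
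\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:esjd}]
For a density $\mu$, let $\alpha(\mu,v)=\int\min\{\mu(\vartheta),\mu(\vartheta+v)\}\,\dd\vartheta$. The acceptance rate is $\E\alpha(\pi_n,v)$, where $v=\ell(nd)^{-1/2}\I(\hth)^{-1/2}\epsilon$. We first remove the dependence of the increment on the data. Let $y$ and $\mathcal G$ be as in the proof of Theorem~\ref{thm:main}, and note that $b\to\infty$.

The conditional densities of $Y_{t_0}$ at $\vartheta$ and at $\vartheta+v$ are within $\sqrt{t_0}\,|v|$ of each other in $L^1$. Hence
\[
|\E\alpha(\pi_n,v)-\E\alpha(\mu_{t_0},v)|\le\sqrt{t_0}\,\E|v|\le\ell/b .
\]
Let $v'=\ell(nd)^{-1/2}\I(y)^{-1/2}\epsilon$, with $v'=0$ if $y\notin\Theta$. On $\mathcal G$, we have $\|\I(y)^{-1/2}-\I(\hth)^{-1/2}\|_\op\le b^2\eta$. The quantity $1-\alpha(\mu,v)$ is the total variation distance between $\mu$ and its translate. Cutting $\mu$ off with the function $\min\{1,\dist(\cdot,\Theta^c)\}$ therefore gives
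\[
|\alpha(\mu,v)-\alpha(\mu,v')|\le\mu\{\dist(\cdot,\partial\Theta)\le1\}+|v-v'|+\int|(v-v')\cdot\nabla\log\mu|\,\dd\mu .
\]
We have $\E|\nabla\log\mu_{t_0}(\theta)|^2\le Cbnd$. Averaging first over $\epsilon$ shows that replacing $v$ by $v'$ changes $\E\alpha(\mu_{t_0},v)$ by $O(b^{5/2}\eta)+o(1)=o(1)$.

Now $\E\alpha(\mu_{t_0},v')=\E\min\{1,\mu_{t_0}(\theta+v')/\mu_{t_0}(\theta)\}$, where $\theta$ is the true parameter. With probability tending to one, $\theta+v'\in\Theta$. In the logarithm of the ratio, the prior contributes $O_\Prob(b^{3/2}\sqrt{d/n}+b^2d/n)$, and the Gaussian factor contributes $O_\Prob(1/b)$.

Given $(\theta,y,\epsilon)$, the data are independent with density $p_\theta$. Put $w_i=2\{\sqrt{p_{\theta+v'}/p_\theta}(X_i)-1\}$. Assumption~\ref{a:reg} and \eqref{eq:fisher} give, in probability,
\[
n\E_\theta\{w_1-v'\cdot s_\theta(X_1)\}^2\le n\eta^2|v'|^2\to0,\qquad\sup|w_1|=O(b\sqrt d\,|v'|)\to0,\qquad n|v'|^2_{\I(\theta)}\to\ell^2 .
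\]
Also $\E_\theta w_1=-\E_\theta w_1^2/4$. The log-likelihood ratio equals $\sum_iw_i-\frac14\sum_iw_i^2+o_\Prob(1)$. By Lindeberg's theorem it converges in law to $N(-\ell^2/2,\ell^2)$, so the acceptance rate tends to $2\Phi(-\ell/2)$.

Finally, $n|v|^2_{\I(\hth)}=\ell^2|\epsilon|^2/d$ converges to $\ell^2$ in $L^1$, which gives the limit of the ESJD. The maximizer of the limit is that of Roberts, Gelman and Gilks (1997).
\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Altmeyer, R. (2022). Polynomial time guarantees for sampling based posterior inference in high-dimensional generalised linear models. arXiv:2208.13296.

Andrieu, C., Lee, A., Power, S. and Wang, A. Q. (2024). Explicit convergence bounds for Metropolis Markov chains: isoperimetry, spectral gaps and profiles. \emph{Ann. Appl. Probab.} 34.

Andrieu, C. and Power, S. (2026). A direct approach to transferring Poincar\'e inequalities from diffusions to Markov chains. arXiv:2612.42881.

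Baxendale, P. H. (2005). Renewal theory and computable convergence rates for geometrically ergodic Markov chains. \emph{Ann. Appl. Probab.} 15.

Belloni, A. and Chernozhukov, V. (2009). On the computational complexity of MCMC-based estimators in large samples. \emph{Ann. Statist.} 37.

Bohr, J. and Nickl, R. (2021). On log-concave approximations of high-dimensional posterior measures and stability properties in non-linear inverse problems. arXiv:2105.07835.

Bousquet, O. (2002). A Bennett concentration inequality and its application to suprema of empirical processes. \emph{C. R. Math. Acad. Sci. Paris} 334.

Chen, Y. and Eldan, R. (2022). Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{Proc. FOCS}.

Davies, E. B. (1987). Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109.

El Alaoui, A., Eldan, R., Gheissari, R. and Piana, A. (2023). Fast relaxation of the random field Ising dynamics. arXiv:2311.06171.

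Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23.

Helffer, B. and Sj\"ostrand, J. (1994). On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74.

Huang, B., Mohanty, S., Rajaraman, A. and Wu, D. X. (2024). Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. arXiv:2411.09075.

Katsevich, A. (2023). Improved dimension dependence in the Bernstein von Mises theorem via a new Laplace approximation bound. arXiv:2308.06899.

M\'easson, C., Montanari, A. and Urbanke, R. (2008). Maxwell construction: the hidden bridge between iterative and maximum a posteriori decoding. \emph{IEEE Trans. Inform. Theory} 54.

Nickl, R. and Wang, S. (2020). On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. arXiv:2009.05298.

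Roberts, G. O., Gelman, A. and Gilks, W. R. (1997). Weak convergence and optimal scaling of random walk Metropolis algorithms. \emph{Ann. Appl. Probab.} 7.

Schmon, S. M. and Gagnon, P. (2022). Optimal scaling of random-walk Metropolis algorithms using Bayesian large-sample asymptotics. \emph{Stat. Comput.} 32. arXiv:2104.06384.

Tang, R. and Yang, Y. (2022). On the computational complexity of Metropolis-adjusted Langevin algorithms for Bayesian posterior sampling. arXiv:2206.06491.

van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.

Wang, R., Chen, X. and Chewi, S. (2026). Sampling from constrained Gibbs measures: with applications to high-dimensional Bayesian inference. arXiv:2602.22369.

Yang, J., Roberts, G. O. and Rosenthal, J. S. (2020). Optimal scaling of random-walk Metropolis algorithms on general target distributions. \emph{Stochastic Process. Appl.} 130.

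}
\end{document}
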